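\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Sing}{\on{SS}}
\newcommand{\As}{\on{As}}
\newcommand{\supp}{\on{supp}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\mic}{\mathrm{mic}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
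\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sT}{\mathsf T}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cg}{\check G}
\newcommand{\tH}{\widetilde H}

\begin{document}

\title{Automorphic D-modules and the Hitchin Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hitchin map sends the singular support of any automorphic D-module onto the asymptotic cone of its support on the stack of local systems. It follows that the de Rham geometric Langlands equivalence restricts to an equivalence over every closed cone in the Hitchin base. The vertex of the base gives the known spectral description of nilpotent singular support. We also determine which of these singular support conditions satisfy a categorical K\"unneth formula.
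\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Geometric Langlands}

\subsubsection{}
Fix a smooth connected projective curve $X$ and a connected reductive group $G$ over an algebraically closed field $k$ of characteristic zero. Write $\LS$ for the derived stack of de Rham local systems on $X$ for the dual group $\cg$. The geometric Langlands theorem \cite{GLC}, in the form conjectured in \cite{AG}, gives a $\QCoh(\LS)$-linear equivalence
\[
\bL_G: D(\Bun_G)\simeq \IndCoh_{\check\cN}(\LS).
\]

\subsubsection{}
The singular support $\Sing(\cF)\subseteq T^*\Bun_G$ of an automorphic D-module $\cF$ is a set of Higgs bundles, and one would like to read it off from $\bL_G(\cF)$. This is understood for a few conditions imposed pointwise on the Higgs field.

By \cite{NY} and \cite{AGKRRV}, nilpotent singular support corresponds to being supported on local systems with restricted variation. Among nilpotent sheaves, irregular singular support corresponds to anti-temperedness \cite{FR}. F\ae rgeman \cite{Fa} showed that central singular support corresponds to maximal anti-temperedness, and deduced K\"unneth formulas from this. Lysenko \cite{Ly} proposed a common generalization of the last two results.

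\subsubsection{}
These results say nothing about the spectral curves that occur in $\Sing(\cF)$ when the Higgs field is generically regular semisimple. Spectral curves are recorded by the Hitchin maps
\[
T^*\Bun_G\xrightarrow{\ h\ }\cB\xleftarrow{\ \check h\ }\on{Higgs}_{\cg},
\]
which have the same base. The functor $\bL_G$ has long been expected to quantize a duality between these two fibrations; see \cite{BD,Ar04,DP}, and \cite{BZ} for a recent account. The classical duality has been constructed over various open subsets of $\cB$ \cite{DP,CZ,To}. Those theorems concern the classical limit alone, and do not describe what $\bL_G$ does to singular support.

In this paper we prove that $\bL_G$ itself is compatible with the two Hitchin maps, for every $G$ and over the entire base.

\subsection{Main results}

\subsubsection{}
Let $\on{Hod}\to\mathbb A^1_\hbar$ be the stack of $\cg$-bundles with $\hbar$-connection \cite{Si}. It is $\LS\times\Gm$ over $\hbar\neq0$ and $\on{Higgs}_{\cg}$ over $\hbar=0$. For a Zariski point $\sigma$ of $\LS$, not necessarily closed, put
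\[
\As(\sigma):=\check h\big(\,\overline{\{\sigma\}\times\Gm}\cap\on{Higgs}_{\cg}\big)\subseteq\cB .
\]
For a set $S$ of points, put $\As(S):=\bigcup_{\sigma\in S}\As(\sigma)$. We call this the \emph{asymptotic cone} of $S$. It consists of the spectral curves of the leading terms of connections that go to infinity in the closure of a point of $S$.

\subsubsection{}
For a field-valued point $\sigma:\Spec K\to\LS$ and $\cF\in D(\Bun_G)$, put $\cF_\sigma:=\sigma_*K\otimes\cF$, using the action of $\QCoh(\LS)$. The \emph{spectral support} $\supp(\cF)$ is the set of points with $\cF_\sigma\neq0$. For compact $\cF$ it is the usual support of the coherent complex $\bL_G(\cF)$.

Let $\cB^\heartsuit\subseteq\cB$ be the open subset where the Higgs field is generically regular semisimple. Our main theorem is the following.

\begin{introthm}\label{t:A}
For every $\cF\in D(\Bun_G)$ we have
\[
h(\Sing(\cF))=\As(\supp(\cF)).
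\]
Moreover, over $\cB^\heartsuit$, the union of the sets $\Sing(\cK\otimes\cF)$ for $\cK\in\QCoh(\LS)$ is the full preimage $h^{-1}(\As(\supp(\cF)))$.
\end{introthm}

Thus over $\cB^\heartsuit$ the theorem computes the whole singular support of every subcategory that is stable under the spectral action.

\subsubsection{}
Let $Z\subseteq\cB$ be a nonempty closed cone, that is, a nonempty closed $\Gm$-stable subset. Write $D_Z(\Bun_G)$ for the category of D-modules with singular support in $h^{-1}(Z)$. Put
\[
\LS_Z:=\{\sigma\mid\As(\sigma)\subseteq Z\},
\]
a union of closed subsets of $\LS$. Write $\IndCoh_{\check\cN}(\LS)_{Z}$ for the subcategory generated by the coherent objects supported in $\LS_Z$.

\begin{introthm}\label{t:B}
The functor $\bL_G$ restricts to an equivalence
\[
D_Z(\Bun_G)\simeq\IndCoh_{\check\cN}(\LS)_{Z}.
\]
In particular, $D_Z(\Bun_G)$ is generated by objects that are compact in $D(\Bun_G)$.
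\end{introthm}

\begin{rem}
For $Z=\{0\}$ the left hand side is the category of sheaves with nilpotent singular support, and Theorem \ref{t:B} is a form of its spectral description in \cite{AGKRRV}. The other precedent for non-abelian $G$ is the work of Beilinson and Drinfeld \cite{BD}. They identify the global differential operators on $\Bun_G$ with functions on opers, with symbols given by the Hitchin map. This is the model for Theorem \ref{t:A} when the spectral support consists of opers.
\end{rem}

\begin{rem}
Theorem \ref{t:A} does not locate the singular support of an individual $\cF$ inside a Hitchin fiber. That finer information should be governed by a Fourier--Mukai transform, and we do not address it.
\end{rem}

\subsubsection{The classical limit of an eigensheaf.}
An eigensheaf defined over $k$ has nilpotent singular support, whatever its eigenvalue. The eigenvalue becomes visible once it is allowed to go to infinity. Let $\kappa\supseteq k$ be algebraically closed and put $\hbar=t^r$ with $r\geq1$. A D-module over $\kappa((t))$ has a \emph{semiclassical support} $\Sing_\hbar$, defined in \S\ref{ss:ss} using the operators $\hbar\partial$ in place of $\partial$. It need not be conical, and it can be empty for a nonzero D-module.

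\begin{introthm}\label{t:C}
Let $\sigma$ be the generic fiber of an $\hbar$-connection over $\kappa[[t]]$ whose special fiber has Hitchin invariant $b$. Let $\cE$ be a nonzero Hecke eigensheaf over $\kappa((t))$ with eigenvalue $\sigma$. Then $\Sing_\hbar(\cE)$ is a nonempty subset of $h^{-1}(b)$. If $b\in\cB^\heartsuit$, it equals $h^{-1}(b)$.
\end{introthm}

\subsubsection{K\"unneth formulas.}
In view of the formulas of \cite{Fa} and \cite{AGKRRV}, one may ask whether the categories $D_Z$ are multiplicative in the group. The answer is as follows.

\begin{introthm}\label{t:D}
Suppose $X$ has genus at least two. Let $G,H$ be nontrivial reductive groups, and let $Z,Z'$ be nonempty closed cones in their Hitchin bases. The functor
\[
D_Z(\Bun_G)\otimes D_{Z'}(\Bun_H)\longrightarrow D_{Z\times Z'}(\Bun_G\times\Bun_H)
\]
is fully faithful. It is an equivalence if and only if both cones are zero or both are the whole base.
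\end{introthm}

\subsubsection{Method.}
The fiber $\cF_\sigma$ is an eigensheaf over the residue field of $\sigma$. Over that field its singular support is nilpotent. We instead regard it as a D-module over $k$. Its singular support then grows, and we compute it from the semiclassical supports along the boundary of a projective model of the field.

Two ideas are borrowed. The computation of covectors on the Hecke stack is due to Nadler and Yun \cite{NY}. The use of a coweight central in a Levi subgroup to produce an isolated critical point comes from \cite[\S20]{AGKRRV}. The proofs of Theorems \ref{t:A} and \ref{t:C} use the spectral action, but not the fact that $\bL_G$ is an equivalence.

\subsection{Structure of the paper}
Section 2 sets up semiclassical support, the spectral action, and models of local systems at infinity. Section 3 bounds the semiclassical support of an eigensheaf over a general base. Section 4 contains the proofs of the four theorems.

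\section{Preliminaries}

\subsection{Notation and conventions}

\subsubsection{}
Subsets of schemes and stacks are sets of Zariski points. We test membership using points over algebraically closed fields, which we enlarge freely. ``Generated'' means generated under colimits and shifts. A \emph{chart} is a smooth map from a smooth quasi-projective $k$-variety.

\subsubsection{}
Let $T\subseteq G$ be a maximal torus, with coweight lattice $\Lambda$ and Weyl group $W$. For $\lambda\in\Lambda$, let $V^\lambda$ be the irreducible representation of $\cg$ with extremal weight $\lambda$. Higgs fields for $G$ take values in $\fg^*\otimes\Omega_X$, and we use an invariant form on $\fg$ when speaking of their Jordan decomposition. Since $\ft^*=\check\ft$, we have
\[
\fg^*/\!/G=\ft^*/\!/W=\check\fg/\!/\cg .
\]
This identifies the two Hitchin bases. We say that $a\in\ft^*$ \emph{represents} an element of $\fg^*$ or $\check\fg$ if they have the same image in this quotient.

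For $G=T$, our Hecke functor $H_{V^\lambda}$ is pullback along $(P,x)\mapsto P(\lambda x)$. We normalize Serre duality so that $\phi$ pulls back to $\langle\lambda,\phi\rangle$ along $x\mapsto P(\lambda x)$. We ignore the cohomological shifts in the normalization of Hecke functors.

The cone $\Nilp=h^{-1}(0)$ defines an isotropic subvariety $\Nilp_U\subseteq T^*U$ for every chart $U\to\Bun_G$; see \cite{Gi} and \cite[Appendix D]{AGKRRV}.

\subsection{Semiclassical support}\label{ss:ss}

\subsubsection{}
Let $R$ be a noetherian $k$-domain of finite Krull dimension, and let $\hbar\in R$ be nonzero. For a smooth $k$-variety $Y$, put $\cD_Y:=D_Y\otimes R[\hbar^{-1}]$. Let $A_Y\subseteq\cD_Y$ be the subalgebra generated by $\cO_Y\otimes R$ and $\hbar T_Y$. It is noetherian, and $A_Y/\hbar$ is the algebra of functions on
\[
\sT Y:=\Spec(R/\hbar)\times T^*Y .
\]
A \emph{lattice} in a quasi-coherent $\cD_Y$-module $M$ is a coherent $A_Y$-submodule $N$; we do not ask that it generate $M$. Define
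\[
\Sing_\hbar(M):=\bigcup_N\supp(N/\hbar N)\subseteq\sT Y .
\]
For a complex, take the union over its cohomology modules. These sets are closed under specialization.

\subsubsection{}
We recall the usual microlocalization (compare \cite{KS}). Commutators in $A_Y$ are divisible by $\hbar$, so modules over $A_Y/\hbar^n$ localize to sheaves on $\sT Y$. For a coherent $A_Y$-module $N$, let $\widehat N$ be the limit of the sheaves $N/\hbar^n$. By the Artin--Rees lemma for the central element $\hbar$, the functor $N\mapsto\widehat N$ is exact and $\widehat N=\widehat A_Y\otimes_{A_Y}N$. Hence
\[
M^{\mic}:=\widehat A_Y[\hbar^{-1}]\otimes_{\cD_Y}M
\]
is exact in $M$ and commutes with colimits.

If $N$ is a lattice, the sections of $\widehat N$ over an affine open set are $\hbar$-complete and $\hbar$-torsion free, and reduce to those of $N/\hbar N$. So $\Sing_\hbar(M)$ is the set of points where the stalk of $M^{\mic}$ is nonzero. This gives the following properties.

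\begin{enumerate}
\item[(S1)] The complexes whose support lies in a given subset are closed under colimits, shifts and summands. One may compute $\Sing_\hbar(M)$ using any family of lattices for which the modules $N[\hbar^{-1}]$ exhaust $M$.
\item[(S2)] A point $m$ lies outside $\Sing_\hbar(M)$ if and only if every local section of $M$ is killed by an element of $A_Y$ whose reduction does not vanish at $m$.
\item[(S3)] For a $D_Y$-module $M$ and $R=k[\hbar]$, we have $\Sing_\hbar(M[\hbar^{\pm1}])=\Sing(M)$. For any $R$ and any $\cD_Y$-module $M$, the projection of $\Sing_\hbar(M)$ to $T^*Y$ lies in $\Sing(M)$, where $M$ is regarded as a D-module over $k$.
\end{enumerate}
For the last assertion, multiply an annihilating operator of order $n$ by $\hbar^n$ and use (S2).

\subsubsection{Stacks.}\label{sss:stacks}
Smooth pullback takes lattices to lattices and commutes with reduction. So $\Sing_\hbar$ is defined on $\Bun_G$, as a subset of $\Spec(R/\hbar)\times T^*\Bun_G$. On a quasi-compact open substack, a module is the union of the lattices $A\cdot M_0$, where $M_0$ runs through its coherent $\cO\otimes R$-submodules. These lattices are compatible with smooth maps of charts. Their reductions therefore descend to coherent sheaves on $\Spec(R/\hbar)\times T^*\Bun_G$ over that substack.

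\subsubsection{Direct images.}
Let $f:Y\to U$ be a smooth projective map of smooth varieties, of relative dimension $d$. Put
\[
\sT_f:=\Spec(R/\hbar)\times(Y\times_UT^*U)\subseteq\sT Y,
\]
and let $\varpi:\sT_f\to\sT U$ be the projection. For a complex $M$ of $\cD_Y$-modules, let $\cG(M)$ be the relative de Rham complex of $M^{\mic}$, shifted by $d$.

\begin{lem}\label{l:push}
The cohomology of $\cG(M)$ is supported on $\sT_f$, and $(f_{*,\mathrm{dR}}M)^{\mic}\simeq R\varpi_*\cG(M)$. Moreover:
\begin{enumerate}
\item[(a)] $\Sing_\hbar(f_{*,\mathrm{dR}}M)\subseteq\varpi(\Sing_\hbar(M)\cap\sT_f)$.
\item[(b)] Let $\Gamma\subseteq\sT_f$ be a closed subset outside which the stalks of $\cG(M)$ vanish. Suppose that $\cG(M)_m\neq0$ and that $m$ is isolated in its fiber of $\Gamma\to\sT U$. Then $\varpi(m)\in\Sing_\hbar(f_{*,\mathrm{dR}}M)$.
\end{enumerate}
\end{lem}

\begin{proof}
The relative de Rham complex of $A_Y$, with differential $\hbar d$, resolves the transfer bimodule $A_{U\leftarrow Y}$. The reduction of this bimodule is a line bundle on $\sT_f$. Therefore
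\[
\cG(M)=\widehat A_{U\leftarrow Y}[\hbar^{-1}]\otimes^L_{\cD_Y}M,
\]
which is supported on $\sT_f$. An element of $A_U$ acts invertibly on $\widehat A_{U\leftarrow Y}$ wherever its reduction does not vanish. So $\widehat A_{U\leftarrow Y}$ is a $\varpi^{-1}\widehat A_U$-module, and we get a natural map $(f_{*,\mathrm{dR}}M)^{\mic}\to R\varpi_*\cG(M)$.

Both sides commute with colimits, since our spaces are noetherian of finite dimension. We may thus take $U$ affine and $M=\cD_Y\otimes\cL$ for a line bundle $\cL$. Both sides are then obtained by inverting $\hbar$ in complexes whose sections over affine open sets are derived $\hbar$-complete. Modulo $\hbar$, the map is the flat base change isomorphism for $Rf_*(\cL\otimes\omega_f)$. This proves the formula.

The stalk of $R\varpi_*\cG(M)$ at $\eta$ is the cohomology of $\cG(M)$ on $\varpi^{-1}(\Spec\cO_\eta)$. The right hand side of (a) is closed under specialization, because $\varpi$ is proper. This gives (a).

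For (b), choose a generization $m'$ of $m$ that is maximal among those with $\cG(M)_{m'}\ne0$. Let $C$ be its closure and put $\eta'=\varpi(m')$. The map $\Gamma\to\sT U$ is quasi-finite at $m$, hence at $m'$. So $m'$ is the only point of $C$ over $\Spec\cO_{\eta'}$. It follows that the composition
\[
\big(R\varpi_*R\underline\Gamma_C\cG(M)\big)_{\eta'}\longrightarrow\big(R\varpi_*\cG(M)\big)_{\eta'}\longrightarrow\cG(M)_{m'}
\]
is the natural map $(R\underline\Gamma_C\cG(M))_{m'}\to\cG(M)_{m'}$. Its cone is the cohomology of $\cG(M)$ on the set of proper generizations of $m'$, which is zero by maximality. Thus the middle term is nonzero. So $\eta'$ lies in the support, and hence so does its specialization $\varpi(m)$.
\end{proof}

Note that $M$ is not assumed to be coherent. This matters, because $\cF_\sigma$ is rarely coherent over $k$.

\subsection{The spectral action}

\subsubsection{}
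For a finite-dimensional representation $V$ of $\cg$, let $H_V:D(\Bun_G)\to D(\Bun_G\times X)$ be the Hecke functor. Let $\cV\in\QCoh(\LS)\otimes D(X)$ be the corresponding universal local system. We use two results from \cite[\S\S4.3--4.5]{Ga}.
\begin{enumerate}
\item[(i)] The category $\QCoh(\LS)$ acts on $D(\Bun_G)$, and $H_V$ is given by the action of $\cV$.
\item[(ii)] The monoidal functor $\on{Rep}(\cg)_{\on{Ran}}\to\QCoh(\LS)$ has a fully faithful right adjoint.
\end{enumerate}
The category $D(X^n)$ is generated by the modules induced from external products of line bundles. So (ii) implies that $\QCoh(\LS)$ is generated by tensor products of the complexes $R\Gamma(X,\cV\otimes\cL)$, for $\cL$ a line bundle on $X$. By (i), such a complex acts as
\[
T_{V,\cL}(\cF):=R\on{pr}_*(H_V(\cF)\otimes\cL),
\]
where $\on{pr}_*$ is the $\cO$-module direct image along $X$.

\subsubsection{}
Let $\sigma\in\LS(K)$ for a field $K\supseteq k$. By an \emph{eigensheaf with eigenvalue $\sigma$} we mean an object $\cE\in D(\Bun_G)\otimes\on{Vect}_K$ admitting $K$-linear isomorphisms
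\[
H_V(\cE)\simeq\cE\boxtimes_KV_\sigma
\]
for all $V$. No compatibility between them will be needed. By (i) and the projection formula, $\cF_\sigma$ is an eigensheaf. Its formation commutes with extension of $K$, so its vanishing and its singular support over $k$ depend only on the underlying point of $\LS$.

\begin{lem}\label{l:gen}
The object $\cF$ lies in the subcategory generated by the $\cF_\sigma$, with $\sigma$ defined over finitely generated fields. Conversely, every $\cK\otimes\cF$ lies in the subcategory generated by the objects obtained from $\cF$ by applying finitely many functors $T_{V,\cL}$.
\end{lem}

\begin{proof}
The second claim was explained above. For the first, recall that $\LS=\LS'/\cg$, where $\LS'$ is the quasi-projective, quasi-smooth scheme of local systems trivialized at a point \cite[\S10]{AG}. Since $\cg$ is reductive, $\cO_{\LS}$ is a summand of the direct image of $\cO_{\LS'}$. The latter is a finite extension of shifts of coherent sheaves on the underlying classical scheme. Each of these lies in the subcategory generated by residue fields \cite{Ne}.
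\end{proof}

\subsection{Models of local systems}

\subsubsection{}
Let $(R,\hbar)$ be as in \S\ref{ss:ss}. Let $K\supseteq R$ be a field, $\sigma\in\LS(K)$, and $s\in\Spec R$. An \emph{$\hbar$-model of $\sigma$ at $s$} consists of:
\begin{itemize}
\item an open subset $X^\circ\subseteq X_R$ containing the generic point of the fiber $X_s$;
\item a $\cg$-bundle with $\hbar$-connection on $X^\circ$;
\item an isomorphism over $X^\circ_K$ with $\sigma$, whose connection is multiplied by $\hbar$.
\end{itemize}
If $\hbar(s)=0$, the model restricts to a Higgs bundle on an open part of $X_s$. We call its Hitchin invariant $b_s$ the \emph{invariant} of the model. Multiplying an $\hbar$-model by a nonzero $v\in R$ gives a $v\hbar$-model.

\begin{lem}\label{l:arc}
The invariant of a model is regular on $X_s$ and lies in $\As(\sigma)$. Conversely, each point of $\As(\sigma)$ is the invariant of a model with $R=\kappa[[t]]$, $\hbar=t^r$ and $X^\circ=X_R$. Here $\kappa$ is algebraically closed, and the generic fiber is a $\kappa((t))$-point of $\LS$ lying over $\sigma$.
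\end{lem}

\begin{proof}
We may assume that $K$ is finitely generated over $R$ as a field. Choose a discrete valuation ring $O$ with fraction field $K$ dominating $\cO_s$. Gluing the model to $\sigma$ gives a bundle with $\hbar$-connection on the complement of finitely many closed points of the regular surface $X_O$. The bundle extends over these points by \cite[Theorem 6.13]{CTS}, and the $\hbar$-connection extends by normality. We obtain an $O$-point of $\on{Hod}$ whose special fiber has invariant $b_s$.

Conversely, every specialization in $\on{Hod}$ is realized by a discrete valuation ring. Complete this ring, extend its residue field, and choose a suitable uniformizer.
\end{proof}

\subsubsection{}
The next lemma plays the role of Simpson's compactification of the de Rham moduli space \cite{Si}.

\begin{lem}\label{l:model}
Let $\overline K$ be the algebraic closure of a finitely generated extension of $k$, and let $\sigma\in\LS(\overline K)$. There is a projective variety $S$, whose function field has algebraic closure $\overline K$, and an effective Cartier divisor $\Delta\subseteq S$ with the following property. If $s\in S$ and $\delta$ is a local equation for $\Delta$ at $s$, then $\sigma$ has a $\delta$-model at $s$. If $s\in\Delta$, its invariant is nonzero.
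\end{lem}

\begin{proof}
Fix a nonconstant function $z\in k(X)$. Over $\overline K(X)$, reduce the connection to a parabolic subgroup $\check L\check U$ that is minimal among those possible. The induced $\check L$-connection is irreducible. By Arinkin's theorem \cite{Ar16}, every irreducible meromorphic connection on a curve has a generic oper structure. The Drinfeld--Sokolov normal form therefore gives a trivialization of $\sigma$ and an element $\tau\in\check T_{\mathrm{ad}}(\overline K(X))$ such that the gauge transform by $\tau$ of the connection is
\[
d+\Big(f+\sum_ja_jp_j+\nu\Big)dz .
\]
Here $f+\on{span}(p_j)$ is a Kostant slice of $\check\fl$, the vector $p_j$ has principal degree $d_j-1\geq0$, the $a_j$ lie in $\overline K(X)$, and $\nu$ takes values in $\check{\mathfrak u}$.

Choose a finitely generated field $K$ over which these data are defined, and a projective model $S$ of $K$. A nonzero $g\in K(X)$ is a ratio of two elements of $K\otimes H^0(X,\cL)$ for some line bundle $\cL$. After blowing up $S$, both elements define morphisms from $S$ to $\mathbb P(H^0(X,\cL))$. Locally on $S$, the function $g$ is then the product of a constant in $K^\times$, its \emph{content}, and a function invertible at the generic point of each fiber $X_s$.

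Arrange this for the nonzero $a_j$ and for the nonzero coordinates of $\nu$ and $\tau$. After a finite extension of $K$ and normalization, the content of $a_j$ is locally of the form $\gamma_j^{d_j}$. After one more blow-up, the fractional ideal generated by $1$ and the $\gamma_j$ is invertible. Its inverse is the ideal of the required divisor $\Delta$. Thus every $\delta\gamma_j$ is regular at $s$, and one of them is a unit if $s\in\Delta$.

Multiply the connection by $\delta$. Conjugate by a constant element of $\check T_{\mathrm{ad}}$ on which the simple roots of $\check L$ take the value $\delta$. The connection form becomes
\[
f+\sum_j\delta^{d_j}a_jp_j+\nu' ,
\]
with $\nu'$ in $\check{\mathfrak u}$. A further constant conjugation by the center of $\check L$ makes $\nu'$ regular at the generic point of $X_s$. The other terms are already regular there. If $s\in\Delta$, some $\delta^{d_j}a_j$ is nonzero on $X_s$, so the form is not nilpotent on $X_s$ by Kostant's theorem.

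It remains to undo $\tau$. Constant elements of $\check T_{\mathrm{ad}}$ lift to $\check T(\overline K)$, so we may assume that $\tau$ is regular at the generic point of $X_s$. Undoing it conjugates the form and adds a multiple of $\delta\,d\log\tau$. This affects neither regularity nor the invariant.
\end{proof}

\section{Semiclassical Support of Eigensheaves}

\subsection{Key proposition}

This section is devoted to the following result.

\begin{prop}\label{p:key}
Let $(R,\hbar)$ be as in \S\ref{ss:ss}, let $K\supseteq R$ be a field, and let $\cE$ be an eigensheaf with eigenvalue $\sigma\in\LS(K)$. Suppose that $\sigma$ has an $\hbar$-model at $s\in\Spec(R/\hbar)$, with invariant $b_s$. Then every point $(s,P,\phi)$ of $\Sing_\hbar(\cE)$ satisfies $h(P,\phi)=b_s$.
\end{prop}

We will compare the two ways of computing the support of $H_V(\cE)$ in the direction of $T^*X$.

\subsection{Functoriality}

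\subsubsection{}
For $\lambda\in\Lambda$, consider the Hecke stack of tuples $(x,P,P',\beta)$, where $\beta:P\simeq P'$ is an isomorphism over $X-x$ of relative position at most $\lambda$. Let $Y$ be its functorial resolution of singularities, with maps
\[
\Bun_G\times X\xleftarrow{\ q\ }Y\xrightarrow{\ p\ }\Bun_G
\]
recording $(P,x)$ and $P'$. On both sides, the Hecke stack is smooth-locally a product with a Schubert variety. Hence $q$ and $(p,x)$ are smooth and projective, of the same relative dimension $d$. The resolution is an isomorphism over the open stratum.

Put $\tH_\lambda:=q_{*,\mathrm{dR}}\,p^!$. By the equivariant decomposition theorem on the affine Grassmannian,
\begin{equation}\label{eq:dec}
\tH_\lambda\simeq\bigoplus_iH_{V^{\mu_i}}[n_i].
\end{equation}
Every $\mu_i$ is a weight of $V^\lambda$, and $V^\lambda$ occurs in the sum.

\subsubsection{}\label{sss:mod}
Let $(P',\phi')$ be a Higgs bundle, $x$ a point of $X$, and $z$ a local coordinate at $x$. Let $a\in\ft^*$ represent $\phi'(x)/dz$, and let $L$ be the centralizer of $a$. We can trivialize $P'$ on the formal disc so that $\phi'\in\fl^*[[z]]dz$ and $\phi'(x)$ has semisimple part $a\,dz$. This follows by successive approximation, because $\on{ad}\phi'(x)$ is invertible on $\fg/\fl$.

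Suppose $\lambda\in\Lambda$ is central in $L$. Let $P$ be the bundle from which $P'$ is obtained by regluing with $z^\lambda$. Since $z^\lambda$ commutes with $\phi'$, the field $\phi'$ defines a regular Higgs field $\phi$ on $P$. We call $(P,\phi)$ the \emph{modification by $\lambda$} of $(P',\phi')$. Below we trivialize $T^*_xX$ by $dz$.

\begin{prop}\label{p:hecke}
Let $\cF$ be any complex of D-modules on $\Bun_G$ over $R[\hbar^{-1}]$.
\begin{enumerate}
\item[(a)] Suppose $(s,P,\phi,x,\xi)\in\Sing_\hbar(\tH_\lambda\cF)$, and let $a$ represent $\phi(x)$. Then $\xi=\langle\mu,a\rangle$ for some weight $\mu$ of $V^\lambda$. Moreover, there is a point $(s,P',\phi')\in\Sing_\hbar(\cF)$ with $(P',\phi')\simeq(P,\phi)$ over $X-x$.
\item[(b)] Suppose $(s,P',\phi')\in\Sing_\hbar(\cF)$, and let $x,a,\lambda,(P,\phi)$ be as in \S\ref{sss:mod}. Then $(s,P,\phi,x,\langle\lambda,a\rangle)\in\Sing_\hbar(\tH_\lambda\cF)$.
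\end{enumerate}
\end{prop}

\begin{proof}
We pull back $q$ to a chart $U\to\Bun_G$ and keep the same notation. Let
\[
C:=Y\times_{p,\Bun_G}T^*\Bun_G\subseteq T^*Y .
\]
Restricting $p^*\phi'$ to the fibers of $q$ defines a section $u$ of the rank $d$ bundle $\Omega_q$ on $C$. Its zero scheme $\Gamma$ is the intersection of $C$ with $q^*T^*(U\times X)$. So the points of $\Gamma$ are the solutions of
\begin{equation}\label{eq:cov}
p^*\phi'=q^*(\phi,\xi).
\end{equation}

\emph{Step 1.} Let us analyze \eqref{eq:cov}, following \cite{NY}. First reglue $P$ and $P'$ simultaneously at a point $x'\neq x$, by an element $v$ of the loop Lie algebra. Pairing this tangent vector with \eqref{eq:cov} gives $\on{Res}_{x'}\langle v,\phi'-\phi\rangle=0$ for all $v$. So $\beta$ identifies $\phi$ and $\phi'$.

Next, trivialize $P$ on the disc at $x$ so that $P'$ is obtained by regluing with $z^\mu$. Here $\mu$ is a weight of $V^\lambda$. Move $x$, keeping fixed both $P$ and the point of the resolved Schubert variety. This replaces $z^\mu$ by $(z-\epsilon)^\mu$, and pairing with \eqref{eq:cov} gives
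\[
\xi=\langle\mu,\phi(x)\rangle .
\]
Since $\phi$ is regular on both bundles, $\phi(x)$ lies in a parabolic subalgebra whose Levi factor is the centralizer of $\mu$. Hence $\xi=\langle\mu,a'\rangle$ for some $a'$ representing $\phi(x)$. As the weights of $V^\lambda$ are $W$-stable, (a) follows from Lemma \ref{l:push}(a).

\emph{Step 2.} On the open stratum, write $\fg_P,\fg_{P'}$ for the two lattices of sections over the disc. The tangent space to the fiber of $q$ is $\fg_P/(\fg_P\cap\fg_{P'})$, and $u$ is the residue pairing with $\phi'$. Equivalently, $u$ is the polar part of $\phi'$ with respect to $P$. So the data of (b) define a point $m\in\Gamma$. By Step 1 it has $\xi=\langle\lambda,\phi(x)\rangle=\langle\lambda,a\rangle$.

Fix $(P',\phi',x)$ and vary $P$. The derivative of $u$ at $m$ is, up to sign, the operator $\on{ad}\phi'$ on $\fg_{P'}/(\fg_P\cap\fg_{P'})$. Because $\lambda$ is central in $L$, this space is a finite-dimensional quotient of $(\fg/\fl)[[z]]$, on which $\on{ad}\phi'$ is invertible. So the derivative is invertible. Consequently, near $m$, the components of $u$ form a regular sequence on the fibers of the smooth map $C\to T^*\Bun_G$, and $\Gamma$ is smooth over $T^*\Bun_G$.

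Exchanging the roles of the two bundles shows that $m$ is isolated in its fiber of $\Gamma\to T^*(U\times X)$.

\emph{Step 3.} By Lemma \ref{l:push}(b), it remains to show that $\cG(p^!\cF)$ has nonzero stalk at $(s,m)$. Suppose first that $\cF$ is a module generated by a lattice $N$ as in \S\ref{sss:stacks}. The de Rham complex of the completed lattice $\widehat{p^*N}$ reduces modulo $\hbar$ to the Koszul complex of $u$ on the pullback of $N/\hbar N$ to $C$.

By Step 2, near $m$ this Koszul complex has cohomology only in the top degree. That cohomology is the pullback of $N/\hbar N$ to $\Gamma$, twisted by a line bundle. By completeness, the de Rham complex itself has cohomology only in the top degree near $m$, and this cohomology is $\hbar$-torsion free. After inverting $\hbar$, its stalk at $(s,m)$ is therefore nonzero exactly when $(s,P',\phi')\in\supp(N/\hbar N)$.

Passing to unions, we see that $\cF\mapsto\cG(p^!\cF)_{(s,m)}$ is t-exact up to a shift. It kills a module exactly when $(s,P',\phi')$ is outside its support. The functor has finite cohomological amplitude, so the same holds for complexes.
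\end{proof}

\begin{cor}\label{c:act}
For $\cF\in D(\Bun_G)$ and $\cK\in\QCoh(\LS)$, we have $h(\Sing(\cK\otimes\cF))\subseteq h(\Sing(\cF))$.
\end{cor}

\begin{proof}
By Lemma \ref{l:gen}, it suffices to treat the functors $T_{V,\cL}$. Let $U$ be an affine chart, and let $M$ be a coherent submodule of a cohomology module of $H_V(\cF)$ on $U\times X$. By \eqref{eq:dec} and Proposition \ref{p:hecke}(a), $\Sing(M)$ is finite over $T^*U\times X$, and the Hitchin image of its projection to $T^*U$ lies in $h(\Sing(\cF))$.

Choose a good filtration on $M$. Then $R\Gamma(X,\on{gr}M\otimes\cL)$ is coherent on $T^*U$ and supported on that projection. The spectral sequence of the filtration shows that $R\Gamma(X,M\otimes\cL)$ has singular support in the same set. Now pass to the union over $M$.
\end{proof}

\subsection{Proof of the key proposition}

\subsubsection{}
We need a way to recover a $W$-orbit from eigenvalues.

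\begin{lem}\label{l:convex}
Let $\kappa\supseteq k$ be a field and let $a,a'\in\ft^*\otimes\kappa$. Assume:
\begin{enumerate}
\item[(i)] for every $\lambda\in\Lambda$ that is central in the centralizer of $a$, there is a weight $\mu$ of $V^\lambda$ with $\langle\lambda,a\rangle=\langle\mu,a'\rangle$;
\item[(ii)] for every $\lambda\in\Lambda$, there is a weight $\mu$ of $V^\lambda$ with $\langle\lambda,a'\rangle=\langle\mu,a\rangle$.
\end{enumerate}
Then $a\in Wa'$.
\end{lem}

\begin{proof}
Identify $\Lambda_\bQ$ with its dual by a positive definite $W$-invariant form. Let $\ell:\kappa\to\bQ$ be $\bQ$-linear, and put $v=\ell(a)$ and $v'=\ell(a')$ in $\Lambda_\bQ$. Recall that the weights of $V^\lambda$ lie in the convex hull of $W\lambda$.

A positive multiple of $v$ is a coweight as in (i). Applying $\ell$ to (i) gives $|v|^2\leq|v||v'|$, so $|v|\leq|v'|$. Applying $\ell$ to (ii), for a positive multiple of $v'$, gives $|v'|^2\leq(wv',v)$ for some $w\in W$. Therefore
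\[
|wv'-v|^2\leq|v|^2-|v'|^2\leq0 .
\]
So every $\ell$ kills $a-wa'$ for some $w$. A $\bQ$-vector space is not a finite union of proper subspaces, so a single $w$ works for all $\ell$.
\end{proof}

\subsubsection{}
\emph{Proof of Proposition \ref{p:key}.} Let $(s,P,\phi)\in\Sing_\hbar(\cE)$. Enlarge the field of definition of this point so as to have a generic point $x$ of $X$ over it. Let $a$ represent $\phi(x)$, and let $a'$ represent the value at $x$ of the Higgs field of the model. It suffices to prove that $a\in Wa'$.

The model gives an $R$-flat lattice $\mathfrak V$ generating $V_\sigma$ over $X^\circ$. Over $(s,x)$, the support of $\mathfrak V/\hbar$ consists of the eigenvalues $\langle\mu,a'\rangle$, for $\mu$ a weight of $V$. Over $X^\circ$ we have $\cE\boxtimes_KV_\sigma=\cE\boxtimes_R\mathfrak V$. Its cohomology modules are exhausted by the lattices $N\boxtimes_R\mathfrak V$, where $N$ is a lattice in a cohomology module of $\cE$. The support of the reduction of such a lattice is the fiber product of the two supports. Using \eqref{eq:dec}, we find that the fiber of $\Sing_\hbar(\tH_\lambda\cE)$ over $(s,x)$ is
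\begin{equation}\label{eq:prod}
\Sing_\hbar(\cE)_s\times\{\langle\mu,a'\rangle\mid\mu\text{ a weight of }V^\lambda\}.
\end{equation}

Proposition \ref{p:hecke}(b) now gives condition (i) of Lemma \ref{l:convex}. On the other hand, \eqref{eq:prod} contains $(P,\phi,\langle\lambda,a'\rangle)$, so Proposition \ref{p:hecke}(a) gives condition (ii). \qed

\section{Proofs}

\subsection{Proof of Theorem \ref{t:C}}

Put $K=\kappa((t))$. Proposition \ref{p:key} gives $\Sing_\hbar(\cE)\subseteq h^{-1}(b)$. It has two further consequences.
\begin{itemize}
\item For $r'>r$, multiplying the given model by $t^{r'-r}$ gives a $t^{r'}$-model with invariant zero. Hence $\Sing_{t^{r'}}(\cE)\subseteq\Nilp$.
\item Take $R=K[y]$, with the variable $y$ as parameter, and multiply the connection of $\sigma$ by $y$. This model has invariant zero. Hence the usual singular support of $\cE$ over $K$ is nilpotent.
\end{itemize}

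\emph{Step 1.} We first find a connection inside $\cE$. Choose a chart $U$ and a nonzero coherent $D_{U_K}$-submodule $M$ of a cohomology module of $\cE$. Each component of its singular support has dimension at least $\dim U$, so is a component of $(\Nilp_U)_K$. In particular, the components of the support of $M$ are defined over $k$.

After shrinking $U$, we may assume that $M$ is supported on $Y_K$, for a smooth irreducible closed subvariety $Y\subseteq U$. Since $\Nilp_U$ is conical and isotropic, we may shrink further so that
\begin{equation}\label{eq:conormal}
\Nilp_U|_Y\subseteq T^*_YU .
\end{equation}
We may also assume that there are \'etale coordinates on $U$ in which $Y$ is a coordinate subspace. Write $\partial_1,\dots,\partial_e$ for the coordinate fields along $Y$, and $\partial_{e+1},\dots$ for the normal ones. By Kashiwara's equivalence, $M=E[\partial_{e+1},\dots]$, where $E$ is a nonzero vector bundle with flat connection on $Y_K$.

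\emph{Step 2.} We show that $\Sing_\hbar(M)$ is nonempty. Let $O$ be the local ring of $Y_{\kappa[[t]]}$ at the generic point of the special fiber. It is a discrete valuation ring preserved by the $\partial_i$. Regard $E$ as a vector space of dimension $n$ over its fraction field.

For each $i\leq e$, choose a cyclic vector $w$ for $\partial_i$ \cite[II.1.3]{De}. Write $\partial_i^nw=\sum_{j<n}c_j\partial_i^jw$, and put
\[
r_i:=\max\Big(0,\ \max_j\frac{-\on{val}(c_j)}{n-j}\Big).
\]
Adjoining a root of $t$ does not change semiclassical supports, so we may assume that the $r_i$ are integers. The $O$-span of the vectors $(t^{r_i}\partial_i)^jw$, for $j<n$, is stable under $t^{r_i}\partial_i$. If $r_i>0$, this operator acts on the reduction modulo $t$ by a companion matrix that is not nilpotent.

Let $r'$ be the largest of the $r_i$, or $0$ if $e=0$. The operators $t^{r'}\partial_i$ commute, and each has bounded powers. Hence they preserve a common $O$-lattice $E_0\subseteq E$ of full rank. If $r'>0$, one of them has powers that do not tend to zero, so it is not nilpotent on $E_0/t$.

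Suppose $r'>r$. Near the generic point of $Y_\kappa$, the lattice $E_0[t^{r'}\partial_{e+1},\dots]$ then shows that $\Sing_{t^{r'}}(M)$ contains a covector that is not conormal to $Y$. This contradicts \eqref{eq:conormal} and the inclusion $\Sing_{t^{r'}}(\cE)\subseteq\Nilp$.

So $r'\leq r$. Then $E_0[\hbar\partial_{e+1},\dots]$ is a lattice for the parameter $\hbar$, and its reduction is nonzero. Thus $\Sing_\hbar(\cE)\neq\emptyset$.

\emph{Step 3.} Suppose $b\in\cB^\heartsuit$, and put $\Sigma=\Sing_\hbar(\cE)$. Since the model is defined on all of $X$, formula \eqref{eq:prod} holds at every $x$. If $b$ is regular semisimple at $x$, then every $\lambda$ is allowed in \S\ref{sss:mod}. By Proposition \ref{p:hecke}(b), $\Sigma$ is stable under all modifications at such points.

Call a Higgs bundle \emph{regular} if its Higgs field is regular at every point. Two regular points of $h^{-1}(b)$ differ by a torsor under the regular centralizer $J_b$ \cite[\S4.3]{Ng}, which is generically a torus. By Steinberg's theorem, this torsor has a rational section. By weak approximation for tori over the function field of $X$, we can choose the section to be regular at the finitely many points where $b$ is not regular semisimple. So the two Higgs bundles differ by modifications of the kind just considered. Thus $\Sigma$ contains all regular points as soon as it contains one.

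Regular points are dense in affine Springer fibers \cite[\S\S3.10, 4.16]{Ng}, and hence in $h^{-1}(b)$. On a chart $U$, the fiber $h^{-1}(b)$ has dimension at most $\dim U$, because it degenerates into $\Nilp_U$. By Gabber's theorem \cite{Gab}, the support of the reduction of a lattice is coisotropic, so its components have dimension at least $\dim U$. Therefore $\Sigma$ contains a component of $h^{-1}(b)$, and so contains a regular point. Being closed under specialization, $\Sigma$ is the whole fiber. \qed

\subsection{Proof of Theorem \ref{t:A}}

\subsubsection{}
We begin with the upper bound for a single eigensheaf.

\begin{thm}\label{t:upper}
Let $\overline K$ be the algebraic closure of a finitely generated extension of $k$, and let $\cE$ be an eigensheaf with eigenvalue $\sigma\in\LS(\overline K)$. Regarding $\cE$ as a D-module over $k$, we have $h(\Sing(\cE))\subseteq\As(\sigma)$.
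\end{thm}

\begin{proof}
Let $U$ be an affine chart with \'etale coordinates, and let $w$ be a section over $U$ of a cohomology module $M$ of $\cE$. We must bound $\Sing(D_Uw)$.

Take $S$ and $\Delta$ from Lemma \ref{l:model}. Let $\cS$ be the blow-up of $S\times\mathbb A^1_\hbar$ along $\Delta\times\{0\}$, so that $\cS$ is projective over $\mathbb A^1_\hbar$. Extend scalars of $\cE$ and $M$ to $\overline K(\hbar)$, which contains the function field of $\cS$.

Let $A$ be the algebra $A_U$ for the ring $k[\hbar]$, that is, the Rees algebra of $D_U$. For affine open subsets $\Spec R\subseteq\cS$, the lattices $(A\otimes_{k[\hbar]}R)\cdot w$ glue to a coherent sheaf $\cN$ of modules over $A\otimes_{k[\hbar]}\cO_\cS$.

\emph{Step 1.} We claim that every point $(s,\phi)$ of $\supp(\cN/\hbar\cN)\subseteq\cS\times T^*U$ satisfies $h(\phi)\in\As(\sigma)$. The ideal $(\delta,\hbar)$ is principal at $s$, so there are two cases.

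Suppose $\hbar=v\delta$ with $v\in\cO_s$. Multiplying the $\delta$-model by $v$ gives an $\hbar$-model at $s$. By Proposition \ref{p:key} and Lemma \ref{l:arc}, $h(\phi)=b_s\in\As(\sigma)$.

Otherwise $\delta=v\hbar$ with $v(s)=0$. We show that no point of the support lies over such an $s$. Since $\delta(s)=0$, the $\delta$-model has nonzero invariant at $s$. Apply Proposition \ref{p:key} with $\delta$ as the parameter. It shows that $\Sing_\delta(M)$ does not meet the zero section over $s$. By (S2), for each point $y$ of $U$ over $s$, the section $w$ is killed by an operator
\[
Q=\sum_\alpha g_\alpha\,(\delta\partial)^\alpha=\sum_\alpha v^{|\alpha|}g_\alpha\,(\hbar\partial)^\alpha,\qquad g_0(s,y)\neq0 .
\]
The second expression shows that $Q$ lies in the algebra for the parameter $\hbar$. Its reduction takes the value $g_0(s,y)\ne0$ on the whole cotangent fiber over $(s,y)$. So this fiber misses $\supp(\cN/\hbar\cN)$.

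\emph{Step 2.} Put $N=\Gamma(\cS,\cN)$. It is a finitely generated $A$-module. Indeed, Serre's proof of the finiteness theorem, by resolving with sums of the sheaves $A\otimes\cO(-n)$, only uses that these algebras are noetherian. So $N$ is a lattice for the ring $k[\hbar]$, and it contains $w$. By (S1) and (S3),
\[
\Sing(D_Uw)\subseteq\supp(N/\hbar N).
\]
Finally, $N/\hbar N$ embeds into $\Gamma(\cS,\cN/\hbar\cN)$. Since $\cS$ is proper over $\mathbb A^1$, this $\cO(T^*U)$-module is supported on the projection of $\supp(\cN/\hbar\cN)$. We conclude by Step 1.
\end{proof}

\subsubsection{}
\emph{Proof of Theorem \ref{t:A}.} By Lemma \ref{l:gen} and Theorem \ref{t:upper},
\[
h(\Sing(\cF))\subseteq\bigcup_{\sigma\in\supp(\cF)}h(\Sing(\cF_\sigma))\subseteq\As(\supp(\cF)).
\]

Conversely, let $\sigma\in\supp(\cF)$ and $b\in\As(\sigma)$. By Lemma \ref{l:arc}, we may represent $\sigma$ by the generic fiber of a $t^r$-connection over $\kappa[[t]]$ with invariant $b$. The eigensheaf $\cF_\sigma$ over $\kappa((t))$ is nonzero. By Theorem \ref{t:C} and (S3), the set $\Sing(\cF_\sigma)$ meets $h^{-1}(b)$. Corollary \ref{c:act}, applied to $\cK=\sigma_*\kappa((t))$, gives $b\in h(\Sing(\cF))$. This proves the first assertion.

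If $b\in\cB^\heartsuit$, the same argument shows that $\Sing(\cF_\sigma)$ contains $h^{-1}(b)$. Together with Corollary \ref{c:act}, this proves the second assertion. \qed

\subsection{Proof of Theorem \ref{t:B}}

By Theorem \ref{t:A}, an object $\cF$ lies in $D_Z(\Bun_G)$ if and only if $\supp(\cF)\subseteq\LS_Z$. If $\tau$ is a specialization of $\sigma$, then $\As(\tau)\subseteq\As(\sigma)$. So $\LS_Z$ is a union of closed subsets.

The stack $\LS$ is a quotient of a quasi-projective scheme by a reductive group. For every closed subset $S\subseteq\LS$, the quasi-coherent complexes supported on $S$ are therefore generated by perfect complexes supported on $S$ \cite{HR}. The category $D(\Bun_G)$ is compactly generated \cite{DG}. Combining these facts with Lemma \ref{l:gen}, we see that $D_Z(\Bun_G)$ is generated by the objects $\cK\otimes\cF_0$, where $\cF_0$ is compact and $\cK$ is perfect with support in $\LS_Z$. These objects are compact, because $\cK$ is dualizable.

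Since $\bL_G$ is $\QCoh(\LS)$-linear, it sends these generators to coherent objects supported in $\LS_Z$. Conversely, a coherent object supported in $\LS_Z$ is killed by $\sigma_*K$ for every $\sigma\notin\LS_Z$. So it comes from $D_Z(\Bun_G)$. \qed

\subsection{Proof of Theorem \ref{t:D}}

By Theorem \ref{t:B}, the embeddings of $D_Z(\Bun_G)$ and $D_{Z'}(\Bun_H)$ have continuous right adjoints. Their tensor product is therefore fully faithful. Every object of its image has spectral support in $\LS_Z\times\LS_{Z'}$. The functor is an equivalence when both cones are the whole base \cite{DG}, and when both are zero \cite[Theorem 16.3.3]{AGKRRV}.

In all other cases we may assume, by symmetry, that $Z$ is not the whole base and $Z'\neq\{0\}$. Choose $k$-points $b\notin Z$ and $0\neq b'\in Z'$. Fix an oper $o$ for $\cg$. Using the Kostant slice, we may add to $o$ any point $c$ of the Hitchin base \cite{BD}. Write $\hbar\cdot c$ for the $\Gm$-action on the base. As in Lemma \ref{l:model}, if $\hbar\cdot c$ is integral, then $o+c$ has an $\hbar$-model whose invariant is the reduction of $\hbar\cdot c$. Fix likewise an oper $o'$ for $\check H$. Over the field $k(y)$, put
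\[
\sigma=o+y\cdot b,\qquad\sigma'=o'+y^2\cdot b' .
\]
Taking $\hbar=y^{-1}$ shows that $b\in\As(\sigma)$. So $\sigma\notin\LS_Z$.

We claim that $\As(\sigma,\sigma')\subseteq Z\times Z'$. Consider a $t^r$-model of the pair as in Lemma \ref{l:arc}. After a finite extension we may regard $y$ as an element of $\kappa((t))$. Let $n\geq0$ be the order of its pole. For a given parameter, the invariant does not depend on the model: apply Theorem \ref{t:C} to a nonzero eigensheaf, which exists because the Langlands functor is an equivalence.

Suppose $r<2n$. Then we obtain a $t^{2n}$-model with invariant zero. But the oper model for $t^{2n}$ has nonzero invariant, a contradiction. So $r\geq2n$, and in particular $r>n$. The oper model for $t^r$ now shows that the invariant has the form $(0,c\cdot b')$ with $c\in\kappa$. This proves the claim.

By Theorem \ref{t:B}, the category $D_{Z\times Z'}(\Bun_G\times\Bun_H)$ contains an object whose spectral support contains $(\sigma,\sigma')$. For instance, take the object corresponding to a perfect complex whose support is the closure of this point. Since $\sigma\notin\LS_Z$, it is not in the image of our functor. \qed

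\end{document}
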